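\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,url,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\nxt}{\operatorname{next}}

\begin{document}
\title{Asymptotic dimension of weakly modular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the asymptotic dimension of a weakly modular graph is bounded by a function of its maximum degree.
Consequently, all Helly groups and all systolic groups have finite asymptotic dimension, and thus also Yu's property~A.
Among these groups are the Garside groups of finite type and the Artin groups of FC type or of large type.
The proof applies to every graph whose distance functions have boundedly many local types, in a sense going back to Cannon,
and in which a single step from any sufficiently distant vertex can get closer to all points of a given ball.
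\end{abstract}

The \emph{asymptotic dimension} of a metric space, defined by Gromov~\cite{gromov}, counts the colors needed
to break the space into bounded pieces so that pieces of the same color are far apart.  A finitely generated group
of finite asymptotic dimension has Yu's property~A~\cite{higsonroe}, and hence is exact~\cite{ozawa}.
A long-standing problem is to decide which forms of nonpositive curvature force the asymptotic dimension of a group to be finite.
The following cases are known:
\begin{itemize}
\item Hyperbolic graphs of bounded degree have finite asymptotic dimension~\cite{gromov,roe}.
\item The asymptotic dimension of a CAT(0) cube complex is at most its dimension, by a theorem of Wright~\cite{wright}.
\item Euclidean buildings~\cite{langschl}, mapping class groups~\cite{bbf} and hierarchically hyperbolic groups~\cite{bhs}
have finite asymptotic dimension.
\item The weaker property~A holds for coarse median spaces of finite rank and bounded geometry~\cite{spakulawright},
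and for uniformly locally finite systolic complexes of dimension two~\cite{hodaosajda}.
\end{itemize}
Two of the main combinatorial notions of nonpositive curvature are not covered by these results.
One is that of a \emph{systolic complex} of arbitrary dimension~\cite{js}.  The $1$-skeletons of these complexes are the
\emph{bridged graphs}, that is, the connected graphs with no isometric cycle of length more than three~\cite{chepoi}.
The other is that of a \emph{Helly graph}, a connected graph in which every family of pairwise intersecting balls has a common vertex.
A group is called \emph{systolic} or \emph{Helly}~\cite{helly} if it acts properly and cocompactly on a locally finite graph of the respective kind.
To the best of our knowledge, for both classes of groups it has been open whether the asymptotic dimension is finite,
and even whether property~A holds.

We settle these problems by working in a class of graphs that contains both the bridged and the Helly graphs.
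Given a base vertex $o$ of a connected graph with distance $d$, a \emph{parent} of a vertex $v$ is a neighbor $p$ of $v$ with $d(o,p)=d(o,v)-1$.
The graph is \emph{weakly modular} if for every choice of $o$, any two adjacent vertices at the same distance from $o$ have a common parent,
and any two distinct parents of a vertex have a common parent.  These are the usual triangle and quadrangle conditions;
see~\cite{ccho} for a thorough account.

\begin{thm}\label{thm-wm}
For every positive integer $\Delta$, the class of (finite or infinite) weakly modular graphs of maximum degree at most $\Delta$
has asymptotic dimension less than $(9M)^M$, where $M=3^\Delta$.
\end{thm}

Our method comes from the work of Dvo\v{r}\'ak and Norin~\cite{dn} on intersection graphs of fat objects (see also~\cite{liunorin}).
They obtain a tree from a laminar system of sets, use a packing condition to show that the resulting tree decomposition
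has small bags (in their case, bags dominated by few vertices), and color along the tree by an induction on the size of the bags,
which extends an argument of Bonamy et al.~\cite{bonamy}.  Their laminar systems are supplied by an ambient space whose dimension is known to be finite.
We have no such space, and we extract the ingredients from the graph itself:
\begin{itemize}
\item A laminar system arises by assigning to each vertex a canonical route leading towards a ball around it,
and grouping the vertices according to the initial segments of their routes.
\item The role of the packing condition is played by the fact that distance functions have only boundedly many local types at each vertex.
\end{itemize}
One round of the coloring does not yet give bounded pieces.  Instead, it makes an additional type appear near every vertex,
which can happen only boundedly many times.

To state the general result we need some definitions.  All graphs are allowed to be infinite.
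In a connected graph $G$, we write $B(x,s)$ for the set of vertices at distance at most $s$ from $x$; radii are always non-negative integers.
Let $G^r$ be the graph on $V(G)$ in which distinct vertices are adjacent when their distance in $G$ is at most $r$.
A coloring of a set $X\subseteq V(G)$, not necessarily proper, is \emph{$(r,D)$-bounded} if any two vertices in the same
monochromatic component of $G^r[X]$ are at distance at most $D$ in $G$.
A class of graphs has \emph{asymptotic dimension} at most $n$ if for every positive integer $r$ there is $D$ such that
the vertex set of each graph in the class has an $(r,D)$-bounded coloring with $n+1$ colors.

A \emph{step} from $g$ is an ordered pair $gh$ of adjacent vertices.  It \emph{approaches} a vertex $y$ if $d(h,y)<d(g,y)$,
and it approaches a set if it approaches each of its elements.  Let $M$ be a positive integer and let $L$ be a function from
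non-negative integers to positive integers.  We say that a connected graph $G$ is \emph{$(M,L)$-navigable} if
for each vertex $g$ we can partition $V(G)$ into at most $M$ parts, called \emph{$g$-classes}, so that the following
conditions hold, where $[y]_g$ denotes the $g$-class containing $y$.
\begin{itemize}
\item[(N1)] If a step $gh$ approaches $y$, then it approaches $[y]_g$, and $[y]_h\subseteq [y]_g$.
\item[(N2)] If $d(g,x)\ge L(s)$, then some step from $g$ approaches $B(x,s)$.
\end{itemize}

\begin{thm}\label{thm-main}
For all $M$ and $L$, the class of $(M,L)$-navigable graphs has asymptotic dimension less than $(9M)^M$.
\end{thm}

Theorem~\ref{thm-wm} follows from Theorem~\ref{thm-main} and the next lemma.  The classes that we use are the
tails by which Cannon~\cite{cannon} bounded the number of cone types.  The verification of (N1) amounts to the stability of intervals
in the sense of Lang~\cite{lang}, which is known for weakly modular graphs~\cite{helly}.

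\begin{lem}\label{lem-nav}
Every weakly modular graph of maximum degree at most $\Delta$ is $(3^\Delta,L)$-navigable, where $L(s)=(\Delta+1)^s$.
\end{lem}
\begin{proof}
Put $y$ and $y'$ in the same $g$-class if the function $v\mapsto d(v,y)-d(v,y')$ is constant on $B(g,1)$.
The class of $y$ is determined by the numbers $d(v,y)-d(g,y)\in\{-1,0,1\}$ for the neighbors $v$ of $g$, and conversely it determines them.
Thus there are at most $3^\Delta$ classes, and a step from $g$ that approaches $y$ approaches $[y]_g$.

Suppose that $gh$ approaches $y$.  We claim that every $v\in B(g,1)$ satisfies
\begin{equation}\label{eq-min}
d(v,y)=\min_{u\in B(h,1)}\bigl(d(v,u)+d(u,y)\bigr),
\end{equation}
that is, some shortest path from $v$ to $y$ meets $B(h,1)$.  If $v=g$ or $d(v,y)>d(g,y)$, there is such a path through $g$.
Otherwise, take $y$ as the base vertex.  Then some parent $p$ of $g$ lies on a shortest path from $v$ to $y$:
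either $v$ itself, or a common parent of $v$ and $g$.  If $p\neq h$, we continue from $p$ to a common parent of $p$ and $h$.
This proves~(\ref{eq-min}).  Now let $y'\in[y]_h$.  Since $g\in B(h,1)$, the step $gh$ approaches $y'$, and so (\ref{eq-min}) holds for $y'$ as well.
The distances to $y$ and to $y'$ differ by a constant on $B(h,1)$, and therefore also on $B(g,1)$.  Hence $y'\in[y]_g$, and (N1) holds.

For (N2), take $g$ as the base vertex, and say that $z$ \emph{precedes} $y$ if $z$ lies on a shortest path from $g$ to $y$.
We claim that if $z$ precedes $y$ and $y'$ is a neighbor of $y$, then $z$ or a parent of $z$ precedes $y'$.
This is clear if $y$ is a parent of $y'$.  Otherwise, some parent $p_0$ of $y$ precedes $y'$, namely $y'$ itself or a common parent of $y$ and $y'$.
Let $y=y_0,y_1,\ldots,y_n=z$ be a path in which each $y_{i+1}$ is a parent of $y_i$.  Suppose that $i<n$ and that we have found a parent $p_i$ of $y_i$ preceding $y'$.
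If $p_i=y_{i+1}$, then $z$ precedes $y'$ and we are done.  If not, let $p_{i+1}$ be a common parent of $p_i$ and $y_{i+1}$.
If we never stop, then $p_n$ is a parent of $z$ preceding $y'$, and the claim follows.

Starting with $z=x$, we apply the claim while adding the vertices of $B(x,s)$ one at a time, each adjacent to an earlier one.
We end with a vertex $z$ that precedes all vertices of $B(x,s)$ and satisfies $d(z,x)<|B(x,s)|\le L(s)$.
If $d(g,x)\ge L(s)$, then $z\neq g$, and the first step of a shortest path from $g$ to $z$ approaches $B(x,s)$.
\end{proof}

A connected locally finite graph with a proper cocompact group action has bounded degree and is quasi-isometric to the group,
and quasi-isometries preserve the asymptotic dimension.  Since Helly graphs and bridged graphs are weakly modular~\cite{ccho},
we obtain the following.

\begin{cor}\label{cor-groups}
A group acting properly and cocompactly on a locally finite weakly modular graph has finite asymptotic dimension.
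In particular, all Helly groups and all systolic groups have finite asymptotic dimension, have property~A, and are exact.
\end{cor}

Corollary~\ref{cor-groups} applies to the weak Garside groups of finite type and the Artin groups of FC type,
which are Helly~\cite{hohelly}; to the Artin groups of large type, which are systolic~\cite{holarge};
and to the finitely presented graphical $C(6)$ and $C(4)$--$T(4)$ small cancellation groups, which are systolic~\cite{op} and Helly~\cite{helly}, respectively.

We add a few remarks on the scope of these results:
\begin{itemize}
\item Theorem~\ref{thm-wm} fails without a bound on the degree, as the grid $\mathbb{Z}^n$ is weakly modular and has asymptotic dimension $n$.
This example gives a lower bound linear in $\Delta$, whereas our upper bound is doubly exponential.
For CAT(0) cube complexes the bound of Wright is much better than ours, and it does not require local finiteness.
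\item The proofs of property~A in~\cite{hodaosajda,spakulawright} rely on intervals that resemble subsets of a grid.
Intervals in Helly graphs can grow exponentially: the strong product of the $3$-regular tree with $\mathbb{Z}$ is Helly,
and the shortest paths from $(v,0)$ to $(v,2n)$ cover a copy of the ball of radius $n$ in the tree.  Our proof makes no use of the size of intervals.
\item The diameter $D$ that we obtain is not linear in $r$.  We do not know whether the graphs of Theorem~\ref{thm-wm} have
bounded Assouad--Nagata dimension, or whether (N1) alone bounds the asymptotic dimension.
\end{itemize}

The remainder of the paper proves Theorem~\ref{thm-main}.  We define the routes in Section~\ref{sec-routes},
and in Section~\ref{sec-tree} we turn them into a tree decomposition with small bags.
Section~\ref{sec-color} contains a coloring lemma for such decompositions, and the rounds are put together in Section~\ref{sec-final}.

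\section{Routes}\label{sec-routes}

In this section and the next one, $G$ is an $(M,L)$-navigable graph with a fixed choice of classes.
For a vertex $g$ and integers $k\ge 1$ and $s\ge 0$, let
$$X(g,k,s)=\{x\in V(G): B(x,s)\text{ meets at least $k$ distinct $g$-classes}\}.$$
Thus $X(g,1,s)=V(G)$ and $X(g,M+1,s)=\emptyset$.
For every vertex $h$ and every set $U\subseteq V(G)$ that is approached by some step from $h$, we fix one such step $hh'$
and write $\nxt(h,U)=h'$.  For other pairs, $\nxt(h,U)$ is undefined.

Fix $g$, $k$, $s$ and a positive integer $r$, and let $X=X(g,k,s)$.  The \emph{route} of a vertex $x\in X$ is constructed as follows.
Let $h_0=g$.  Given $h_t$, let $U_t$ be the union of the $h_t$-classes that meet $B(x,s)$.
If $U_t$ consists of exactly $k$ of these classes and $\nxt(h_t,U_t)$ is defined, let $h_{t+1}=\nxt(h_t,U_t)$.
Otherwise the route stops, and we set $\ell=t$.  Each step approaches $x$, so the route does stop.
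We write $h_t(x)$, $U_t(x)$ and $\ell(x)$ when several routes are involved.

\begin{obs}\label{obs-route}
The route of each $x\in X$ has the following properties.
\begin{enumerate}
\item[(a)] We have $U_0\supseteq U_1\supseteq\cdots\supseteq U_\ell$, and each $U_t$ consists of at least $k$ distinct $h_t$-classes.
\item[(b)] We have $x\in X(h_\ell,k+1,s)\cup B(h_\ell,L(s))$.
\item[(c)] For every vertex $z$, at most $2d(x,z)$ steps of the route fail to approach $z$.
\end{enumerate}
\end{obs}
\begin{proof}
For $t<\ell$, the step $h_th_{t+1}$ approaches each $y\in B(x,s)$, and so $[y]_{h_{t+1}}\subseteq[y]_{h_t}$ by (N1).
Hence $U_{t+1}\subseteq U_t$, and the number of classes meeting $B(x,s)$ does not decrease along the route.  As $x\in X$, this gives (a).

By (a), the route stops either because $B(x,s)$ meets more than $k$ classes, or because no step from $h_\ell$ approaches $U_\ell$.
In the latter case, no step from $h_\ell$ approaches $B(x,s)$ by (N1), and so $d(h_\ell,x)<L(s)$ by (N2).  This proves (b).

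For (c), consider the integer $d(h_t,z)-d(h_t,x)$, whose absolute value is at most $d(x,z)$.
Since every step approaches $x$, this integer never decreases with $t$, and it increases at each step that does not approach $z$.
\end{proof}

By Observation~\ref{obs-route}(b), we make progress on replacing $g$ by the end of the route of $x$.
However, the routes of nearby vertices may end in many different places, and we need them to agree on the replacement.
To gain some freedom, we enlarge the ball around $x$.  For an integer $j\ge 0$, let $\tau_j(x)$ be the smallest $t$
such that $t=\ell(x)$ or $B(x,s+jr)\not\subseteq U_t(x)$.  Then
$$\ell(x)=\tau_0(x)\ge\tau_1(x)\ge\tau_2(x)\ge\cdots.$$

\begin{lem}\label{lem-times}
Let $x\in X$ and $j\ge 0$.
\begin{enumerate}
\item[(a)] If $\tau_j(x)\le t\le\ell(x)$, then $x\in X(h_t(x),k+1,s+jr)\cup B(h_t(x),L(s))$.
\item[(b)] If $y\in X$ and $d(x,y)\le r$, then $\tau_{j+1}(x)\le\tau_j(y)$, and $U_t(x)=U_t(y)$ for all $t<\tau_{j+1}(x)$.
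\end{enumerate}
\end{lem}
\begin{proof}
For $t=\ell(x)$, part (a) follows from Observation~\ref{obs-route}(b).  If $t<\ell(x)$, then $\tau_j(x)<\ell(x)$,
and so $B(x,s+jr)$ has a vertex outside of $U_{\tau_j(x)}(x)\supseteq U_t(x)$.  This ball thus meets
the $k$ classes forming $U_t(x)$ and at least one more.

We prove by induction on $t<\tau_{j+1}(x)$ that $U_t(y)=U_t(x)$ and $t<\tau_j(y)$.
By the induction hypothesis, $h_t(y)$ is defined and equal to $h_t(x)$.  Since $t<\tau_{j+1}(x)$, the route of $x$ does not stop at time $t$, and
$$B(y,s)\subseteq B(y,s+jr)\subseteq B(x,s+(j+1)r)\subseteq U_t(x).$$
It follows that $U_t(y)\subseteq U_t(x)$.  The former set consists of at least $k$ classes and the latter of exactly $k$, so they are equal.
Therefore the route of $y$ does not stop at time $t$ either, and $B(y,s+jr)\subseteq U_t(y)$.  Hence $t<\tau_j(y)$.
\end{proof}

\section{Laminar systems and tree decompositions}\label{sec-tree}

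In a rooted forest, we write $a\preceq u$ and call $a$ an \emph{ancestor} of $u$ if $a$ lies on the path from $u$ to its root;
we allow $a=u$.  A \emph{bag system of order $w$} assigns to each node $u$ a set $\beta(u)$ of at most $w$ ancestors of $u$, so that
\begin{itemize}
\item $u\in\beta(u)$, and
\item if $u$ has a parent $u'$, then $\beta(u)\setminus\{u\}\subseteq\beta(u')$.
\end{itemize}
In particular, if $a\in\beta(u)$, then $a$ belongs to the bags of all nodes on the path from $u$ to $a$.
A \emph{hop} is a move from a node $u$ to its parent or to a node of $\beta(u)$.
For a tree, adding to each bag the parent of its node gives a tree decomposition of width at most $w$ of the graph formed by the hops.

We keep the notation of Section~\ref{sec-routes} and assume that $X\neq\emptyset$.  For $x\in X$ and $0\le t\le\ell(x)$, let
$$v_t(x)=(U_0(x),\ldots,U_{t-1}(x)).$$
These sequences, ordered by the prefix relation, are the nodes of a tree $T$ whose root is the empty sequence.
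It is the tree of the laminar system formed by the sets of vertices whose routes start with a given sequence.
Note that $v_t(x)$ determines $h_0(x),\ldots,h_t(x)$, including the last of these vertices, since the function $\nxt$ was fixed in advance.

The difference $\tau_1(x)-\tau_j(x)$ can be arbitrarily large.  The next lemma shows that the corresponding nodes are nevertheless close
in a graph of bounded treewidth, and that one such graph works for all $x$.

\begin{lem}\label{lem-bags}
The tree $T$ has a bag system of order $M$ such that for all $x\in X$ and $j\ge 1$,
the node $v_{\tau_j(x)}(x)$ can be reached from $v_{\tau_1(x)}(x)$ by at most $4(s+jr)+1$ hops.
\end{lem}
\begin{proof}
Consider a node $u=(U_0,\ldots,U_{t-1})$, and let $h_0,\ldots,h_t$ be the vertices that it determines.
For $0\le i<t$ and $z\in V(G)$, we say that step $i$ is \emph{free for $z$} if $z\notin U_i$ and $h_ih_{i+1}$ approaches $z$.
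Let $e(u,z)$ be the smallest $i\in\{0,\ldots,t\}$ such that all of the steps $i,\ldots,t-1$ are free for $z$.
We let $\beta(u)$ consist of the ancestors of $u$ at depths $e(u,z)$ for $z\in V(G)$.

If $t=0$, or if $z$ belongs to the non-empty set $U_{t-1}$, then $e(u,z)=t$.  Thus $u\in\beta(u)$.
If $u$ has a parent $u'$, then $e(u,z)$ equals $t$ or $e(u',z)$, and so $\beta(u)\setminus\{u\}\subseteq\beta(u')$.

To bound the size of the bag, suppose that $z$ and $z'$ are in the same $h_{i+1}$-class and that step $i$ is free for $z$.
By (N1), $z$ and $z'$ are in the same $h_i$-class and $h_ih_{i+1}$ approaches $z'$.  As $U_i$ is a union of $h_i$-classes, we also have $z'\notin U_i$.
Hence step $i$ is free for $z'$.  Applying this for $i=t-1,t-2,\ldots,e(u,z)$, we see that $[z]_{h_t}=[z']_{h_t}$ implies
$e(u,z')\le e(u,z)$, and equality follows by symmetry.  So $e(u,z)$ depends only on the $h_t$-class of $z$, and $|\beta(u)|\le M$.

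Now let $x\in X$ and $j\ge 1$, and write $\tau=\tau_j(x)$.  We can assume that $\tau<\tau_1(x)$.  Then $\tau<\ell(x)$, and
there is a vertex $z\in B(x,s+jr)\setminus U_\tau(x)$.  By Observation~\ref{obs-route}(a), we have $z\notin U_i(x)$ for all $i\ge\tau$.
By Observation~\ref{obs-route}(c), all but at most $2(s+jr)$ of the steps $\tau,\ldots,\ell(x)-1$ are thus free for $z$.
On the other hand, if $\tau>0$, then $z\in U_{\tau-1}(x)$ by the minimality of $\tau$, and so step $\tau-1$ is not free for $z$.
Consequently, $e(v_t(x),z)\ge\tau$ whenever $t\ge\tau$.

Start with $t=\tau_1(x)$, and hop from $v_t(x)$ to $v_i(x)$, where $i=e(v_t(x),z)$.  If $i=\tau$, we are done.
Otherwise step $i-1\ge\tau$ is not free for $z$; we hop to the parent $v_{i-1}(x)$ and repeat.
Each repetition uses two hops and passes a different step that is not free, so at most $4(s+jr)+1$ hops are made in total.
\end{proof}

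\section{Coloring along tree decompositions}\label{sec-color}

Each vertex of $X$ now has a path of acceptable nodes in $T$, and the paths of nearby vertices interlace.
We show that with a bounded number of colors, we can make each monochromatic component agree on a node.
The marking of nodes and the induction on the order in the following proof are adapted from
the arguments for tree decompositions in~\cite{bonamy,dn}.  Unlike there, a vertex has to select a node from its own path,
which we achieve by averaging along the path.  It is essential that the number of colors does not depend on $C$.

\begin{lem}\label{lem-select}
Let $C\ge 1$ and $w\ge 0$ be integers, let $m=4C$, and let $F$ be a rooted forest with a bag system of order $w$.
Let $H$ be a graph, and suppose that each $x\in V(H)$ is assigned nodes $u_m(x)\preceq\cdots\preceq u_1(x)$ of $F$ so that
\begin{enumerate}
\item[(i)] whenever $x$ and $y$ are adjacent, $u_1(x)$ and $u_1(y)$ are comparable, and $u_{j+1}(x)\preceq u_j(y)$ for $1\le j<m$; and
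\item[(ii)] for every $x$, the node $u_m(x)$ can be reached from $u_1(x)$ by at most $Cm$ hops.
\end{enumerate}
Let $P(x)$ be the path of $F$ between $u_m(x)$ and $u_1(x)$.
Then $H$ has a coloring with at most $8w$ colors such that for each monochromatic component $K$,
the paths $P(x)$ for $x\in V(K)$ have a node in common.
\end{lem}
\begin{proof}
We use induction on $w$.  If $w=0$, then $F$ and $H$ are empty, so suppose that $w\ge 1$.

We \emph{mark} some nodes of $F$, in the order of increasing depth.  All roots are marked.  Any other node $u$ is marked if and only if
$\beta(u)\cap\beta(a)=\emptyset$, where $a$ is the nearest marked ancestor of $u$ distinct from $u$.
Let $\delta(u)$ be the number of marked ancestors of $u$.  A hop decreases $\delta$ by at most one.
This is clear for a hop to the parent.  If a hop from $u$ to $c\in\beta(u)$ decreased $\delta$ by two or more,
then the path from $u$ to $c$ would contain two consecutive marked nodes.  Both of their bags would contain $c$, contrary to the marking rule.
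By (ii), we conclude that
\begin{equation}\label{eq-range}
R(x):=\delta(u_1(x))-\delta(u_m(x))\le Cm\qquad\text{for every $x\in V(H)$.}
\end{equation}

Let $H_0$ be the subgraph of $H$ induced by the vertices $x$ for which $P(x)$ has no marked node.
Let $F_0$ be the rooted forest obtained from $F$ by deleting the marked nodes, and for a node $u$ of $F_0$,
let $\beta_0(u)$ consist of the elements of $\beta(u)$ that are ancestors of $u$ in $F_0$.  This is a bag system on $F_0$.
If $a$ is the nearest marked ancestor of $u$, then $\beta(u)$ contains an element of $\beta(a)$.  This element is an ancestor of $a$,
and so it is not in $\beta_0(u)$.  Hence $\beta_0$ has order $w-1$.
The hops given by (ii) stay within $P(x)$, so for $x\in V(H_0)$ they are also hops of $F_0$.
For adjacent $x,y\in V(H_0)$, condition (i) shows that one of $u_1(x)$ and $u_1(y)$ lies on both $P(x)$ and $P(y)$.
These paths are thus in the same component of $F_0$, and (i) holds in $F_0$ as well.
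By the induction hypothesis, $H_0$ has a coloring of the required kind with at most $8(w-1)$ colors.

We color the remaining vertices with eight new colors.  For such a vertex $x$, let $I(x)$ be the set of values of $\delta$ on the marked nodes of $P(x)$.
It is a non-empty interval of integers, its maximum is $\delta(u_1(x))$, and its minimum is $\delta(u_m(x))$ or $\delta(u_m(x))+1$.  Define
$$\mu(x)=\frac1m\sum_{j=1}^m\delta(u_j(x))\qquad\text{and}\qquad
q(x)=\begin{cases}1&\text{if $R(x)\le 2C$,}\\ 2C&\text{otherwise.}\end{cases}$$
Some element of $I(x)$ differs from $\mu(x)$ by at most one.  Since $|I(x)|\ge\max(1,R(x))\ge q(x)$,
this element lies in a set of $q(x)$ consecutive elements of $I(x)$.  We can therefore choose a multiple $b(x)\in I(x)$ of $q(x)$ with
$|b(x)-\mu(x)|\le q(x)$.  Let $a(x)$ be the marked node of $P(x)$ with $\delta(a(x))=b(x)$, and give $x$ the color
$$\bigl(q(x),\; (b(x)/q(x))\bmod 4\bigr).$$

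It suffices to prove that $a(x)=a(y)$ whenever $x$ and $y$ are adjacent and have the same new color.  Let $q=q(x)=q(y)$.
By (i), we have $\delta(u_{j+1}(x))\le\delta(u_j(y))$ for $1\le j<m$, and also $\delta(u_m(x))\le\delta(u_1(y))$.  Hence
$$m(\mu(x)-\mu(y))\le\delta(u_1(x))-\delta(u_m(y))\le R(x)+R(y).$$
The right-hand side is at most $mq$: for $q=1$ it is at most $4C=m$, and for $q=2C$ we use~(\ref{eq-range}).
By symmetry, $|\mu(x)-\mu(y)|\le q$, and so $|b(x)-b(y)|\le 3q$.  As $b(x)\equiv b(y)\pmod{4q}$, we get $b(x)=b(y)$.
Since $u_1(x)$ and $u_1(y)$ are comparable, so are $a(x)$ and $a(y)$.  Distinct comparable marked nodes have distinct values of $\delta$,
and thus $a(x)=a(y)$.
\end{proof}

\section{The asymptotic dimension of navigable graphs}\label{sec-final}

It remains to apply Lemma~\ref{lem-select} once for each possible number of classes.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
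Let $N_{M+1}=0$, and let $N_k=8M(N_{k+1}+1)$ for $1\le k\le M$.  Fix a positive integer $r$.
We prove the following statement by downward induction on $k\in\{1,\ldots,M+1\}$.
\begin{quote}
For every $s\ge 0$ there is a number $D_k(s)$ such that for every $(M,L)$-navigable graph $G$ and every $g\in V(G)$,
the set $X(g,k,s)$ has an $(r,D_k(s))$-bounded coloring with at most $N_k$ colors.
\end{quote}
For $k=M+1$ the set is empty, and we take $D_{M+1}(s)=0$.  Suppose that $k\le M$, and define
$$C=4s+4r+1,\qquad m=4C,\qquad D_k(s)=\max\bigl(D_{k+1}(s+mr),\,2L(s)\bigr).$$

Let $X=X(g,k,s)$, which we can assume to be non-empty, and let $H=G^r[X]$.
Let $T$ be the tree from Section~\ref{sec-tree}, with the bag system of Lemma~\ref{lem-bags}.
For $x\in X$ and $j\ge 0$, let $u_j(x)=v_{\tau_j(x)}(x)$.
If $x$ and $y$ are adjacent in $H$, then Lemma~\ref{lem-times}(b) gives $u_{j+1}(x)\preceq u_j(y)$ for every $j\ge 0$.
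In particular, $u_1(x)$ and $u_1(y)$ are both ancestors of $u_0(y)$, and so they are comparable.
By Lemma~\ref{lem-bags}, the node $u_m(x)$ can be reached from $u_1(x)$ by at most $4(s+mr)+1\le Cm$ hops.
Hence Lemma~\ref{lem-select} applies, and gives a coloring $\varphi$ of $H$ with at most $8M$ colors.

Let $K$ be a monochromatic component of $\varphi$, let $u$ be a node common to the paths $P(x)$ for $x\in V(K)$,
and let $t$ be the depth of $u$.  For every $x\in V(K)$ we have $u=v_t(x)$ and $\tau_m(x)\le t\le\ell(x)$.
The vertex $h=h_t(x)$ is determined by $u$, so it is the same for all $x\in V(K)$.  By Lemma~\ref{lem-times}(a),
$$V(K)\subseteq X(h,k+1,s+mr)\cup B(h,L(s)).$$
Color the vertices of $K$ that belong to $X(h,k+1,s+mr)$ using the induction hypothesis, and give one additional color to all other vertices of $K$.
This is an $(r,D_k(s))$-bounded coloring $\psi_K$ of $V(K)$ with colors from $\{1,\ldots,N_{k+1}+1\}$.

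Assign to each $x\in X$ the pair $(\varphi(x),\psi_K(x))$, where $K$ is the monochromatic component of $\varphi$ containing $x$.
At most $8M(N_{k+1}+1)=N_k$ pairs are used.  Every monochromatic component of this coloring lies within one component $K$,
where it is monochromatic under $\psi_K$.  The coloring is thus $(r,D_k(s))$-bounded, which completes the induction.

Since $X(g,1,0)=V(G)$, the vertex set of every $(M,L)$-navigable graph has an $(r,D_1(0))$-bounded coloring with at most
$$N_1=\sum_{i=1}^M(8M)^i\le(8M+1)^M\le(9M)^M$$
colors.  As $N_1$ does not depend on $r$, the asymptotic dimension is at most $N_1-1<(9M)^M$.
\end{proof}

\end{document}
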